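\documentclass{amsart}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\Vp}{\mathbb{V}^{\perp}}
\newcommand{\PV}{P_{\mathbb{V}^{\perp}}}
\newcommand{\PVs}{P_{\mathbb{V}^{\perp}\#}}
\newcommand{\dk}{d_{\mathbb{H}}}
\newcommand{\G}{\mathcal{G}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\title[Vertical projections in the Heisenberg groups]{The sharp a.e.~lower bound for Hausdorff dimension under vertical projections in the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract} It is proved that the vertical projections of an analytic set $A$ in the first Heisenberg group almost surely have Hausdorff dimension at least $\min\{\dim A,3\}$, as conjectured by Balogh, Durand-Cartagena, Fässler, Mattila and Tyson. The corresponding conjecture is also proved in every higher Heisenberg group, for vertical subgroups of every codimension.
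\end{abstract}
\maketitle

\section{Introduction}
The purpose of this article is to find the optimal a.e.~lower bound for the Hausdorff dimension of vertical projections in the Heisenberg groups. By Marstrand's theorem \cite{marstrand}, almost every orthogonal projection of a planar Borel set has the largest dimension that it could have. The search for a Heisenberg version of this theorem was started in \cite{BDFMT,BFMT}. For vertical projections the expected statement has remained open, in the first Heisenberg group for sets of dimension between 2 and 3, and in the higher groups for most dimensions.

The definitions are as follows. Identify $\C^n$ with $\R^{2n}$, write $\langle \cdot,\cdot\rangle$ for the real inner product, and let $\omega(z,\zeta)=\langle iz,\zeta\rangle$ be the symplectic form. The Heisenberg group $\Hn$ is $\C^n\times\R$ with the product
\[ (z,t)\ast(\zeta,\tau)=\left(z+\zeta,\ t+\tau-2\omega(z,\zeta)\right). \]
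Put $\|(z,t)\|_{\mathbb{H}}=\left(|z|^4+t^2\right)^{1/4}$. The Korányi distance between $p=(z,t)$ and $q=(\zeta,\tau)$ is
\[ \dk(p,q)=\left\|q^{-1}\ast p\right\|_{\mathbb{H}}=\left(|z-\zeta|^4+|t-\tau-2\omega(z,\zeta)|^2\right)^{1/4}. \]
This is a left invariant metric \cite{cygan}, bi-Lipschitz equivalent to the Carnot-Carathéodory metric. The dimension $\dim$ and the Hausdorff measures $\mathcal{H}^s_{\mathbb{H}}$ will always be taken with respect to $\dk$.

A real subspace of $\C^n$ is isotropic if $\omega$ vanishes on it. For $1\le m\le n$, let $G_h(n,m)$ be the set of $m$-dimensional isotropic subspaces. The unitary group $U(n)$ acts transitively on $G_h(n,m)$, and ``a.e.'' will refer to the invariant probability measure $\mu$. Each $V\in G_h(n,m)$ determines a horizontal subgroup $\mathbb{V}=V\times\{0\}$ and a vertical subgroup $\Vp=V^{\perp}\times\R$; the latter has Hausdorff dimension $2n+2-m$. If $\pi_V$ and $\pi_{V^\perp}$ are the orthogonal projections in $\C^n$, the vertical projection $\PV:\Hn\to\Vp$ is
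\[ \PV(z,t)=(z,t)\ast(-\pi_Vz,0)=\left(\pi_{V^\perp}z,\ t-2\omega(\pi_Vz,\pi_{V^\perp}z)\right). \]
When $n=1$, the isotropic subspaces are the lines $V_\theta=\R e^{i\theta}$ with $\theta\in[0,\pi)$, and $d\mu=d\theta/\pi$.

In \cite[Conjecture 1.5]{BDFMT} it was conjectured that every Borel set $A\subseteq\mathbb{H}^1$ satisfies
\begin{equation}\label{conjecture} \dim P_{\mathbb{V}_\theta^\perp}A\ge\min\{\dim A,3\}\quad\text{for a.e.~$\theta\in[0,\pi)$,} \end{equation}
and this was verified for $\dim A\le1$. After an improvement by Fässler and Hovila \cite{FH} for $\dim A>2$, Harris \cite{H20} obtained the a.e.~bound
\begin{equation}\label{harrisb} \dim P_{\mathbb{V}_\theta^\perp}A\ge\begin{cases}\frac{\dim A}{2}&\text{if } 2<\dim A\le\frac52\\ \frac{\dim A(\dim A+2)}{4\dim A-1}&\text{if } \frac52<\dim A\le4,\end{cases} \end{equation}
and later \cite{H23} the bound $\min\{(1+\dim A)/2,2\}$ for $\dim A>1$. Fässler and Orponen \cite{FO} proved \eqref{conjecture} for $\dim A\le2$ and for $\dim A\ge3$, and showed that
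\begin{equation}\label{fob} \dim P_{\mathbb{V}_\theta^\perp}A\ge\max\{2,\ 2\dim A-3\}\quad\text{for a.e.~$\theta$,}\quad 2<\dim A<3. \end{equation}
Harris then proved that the projections have positive area a.e.~when $\dim A>3$ \cite{H25}, and that their \emph{packing} dimension is a.e.~at least $\dim A$ when $2<\dim A<3$ \cite{H24}. For Hausdorff dimension, \cite[Theorem 1.2]{H24} improves \eqref{fob} when $2<\dim A<\frac18(17+\sqrt{33})$, but does not reach \eqref{conjecture} at any point of $(2,3)$. For instance, if $\dim A=5/2$ then \eqref{harrisb}, \eqref{fob} and \cite{H24} give $5/4$, $2$ and $7/3$ respectively.

For $n\ge2$, the a.e.~inequality $\dim\PV A\ge\dim A$ was proved for $\dim A\le1$ in \cite{BFMT}. Harris, Huynh and Román-García \cite{HHR} obtained the lower bound $\dim A-1$ for $2\le\dim A\le2n+1-m$, and stated the extension of \eqref{conjecture} to $\Hn$ as \cite[Conjecture 1.4]{HHR}. The main theorem confirms both conjectures in full.

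\begin{theorem}\label{maintheorem} Let $1\le m\le n$, and let $A\subseteq\Hn$ be an analytic set. Then
\[ \dim\PV A\ge\min\{\dim A,\ 2n+2-m\}\quad\text{for a.e.~$V\in G_h(n,m)$.} \]
If $\dim A>2n+2-m$, then $\mathcal{H}^{2n+2-m}_{\mathbb{H}}(\PV A)>0$ for a.e.~$V\in G_h(n,m)$. In particular, \eqref{conjecture} holds for every analytic set $A\subseteq\mathbb{H}^1$.
\end{theorem}

The bound is optimal for each value $s$ of $\dim A$, by the examples used for $n=1$ in \cite{FO}. If $s\le2$, take an $s$-dimensional subset of the vertical axis, which every $\PV$ fixes. If $s>2$, take $A=K\times[0,1]$, where $K\subseteq\C^n$ is a compact set whose Euclidean Hausdorff and box dimensions equal $s-2$. Then $\dim A=s$, and $\PV A$ lies in $\pi_{V^\perp}(K)\times\R$, which has dimension at most $\min\{s,2n+2-m\}$.

One ingredient of the proof is an $L^2$ inequality in terms of the Korányi energy
\[ I_s(\nu)=\iint\dk(p,q)^{-s}\,d\nu(p)\,d\nu(q). \]

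\begin{theorem}\label{energy} Let $1\le m\le n$, and let $\nu$ be a finite, compactly supported Borel measure on $\Hn$ with $I_{2n+2-m}(\nu)<\infty$. Then $\PVs\nu$ has a density in $L^2(\Vp)$ for a.e.~$V$, and
\[ \int_{G_h(n,m)}\left\|\PVs\nu\right\|_{L^2(\Vp)}^2\,d\mu(V)\le C_n\,I_{2n+2-m}(\nu). \]
\end{theorem}

For $n=1$, a discretised $L^2$ estimate for 3-dimensional measures was proved in \cite{FO} using a Kakeya inequality for plates, and an $L^{3/2}$ estimate was proved in \cite{H25}. The proof of Theorem~\ref{energy} needs only Gaussian integrals.

To prove Theorem~\ref{maintheorem}, one has to bound how often two points of an $s$-dimensional measure have projections within Korányi distance $\delta$; the bound required is $\delta^s$. Theorem~\ref{energy} gives the bound $\delta^{s-1}$ for the Euclidean distance. The main new observation is that, if the $\C^n$-components of the two points are much more than $\delta$ apart, then after a localisation their projections are less likely to be $\delta$-close in the Korányi metric than in the Euclidean metric, by the missing factor $\delta$ (Lemma~\ref{transversality}). The remaining pairs lie in Euclidean balls of radius about $\delta$. For $n\ge2$ they are handled by a sublevel set estimate. For $n=1$ they are handled by treating the last coordinate of $\PV$ as a restricted family of projections onto lines. This idea is due to Fässler and Orponen \cite{FO}, and it was applied inside small Euclidean balls, together with a bound for the Euclidean size of the projections, by Harris \cite{H24}. The argument in \cite{H24} needs lower bounds for the measure of these balls, which is why it yields packing dimension. The separation into two kinds of pairs removes that need.

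\subsection{Notation and preliminaries}
The integers $1\le m\le n$ are fixed from now on, and
\[ \G=G_h(n,m),\qquad k=2n-m. \]
Thus $\Vp$ is a vector space of dimension $k+1$, with Hausdorff dimension $k+2$. Integrals over $\Hn$ and its linear subspaces are with respect to Lebesgue measure unless another measure is shown. As an orbit of $U(n)$, the space $\G$ is a compact, connected, real analytic manifold. It will be given an invariant Riemannian metric, so that $\mu$ is its normalised volume.

The Euclidean norm is denoted by $|\cdot|$, and $B_E(x,r)$, $B_{\mathbb{H}}(x,r)$ are closed Euclidean and Korányi balls. The pushforward of $\nu$ under $f$ is $f_\#\nu$. The notation $a\lesssim b$ stands for $a\le Cb$, where $C$ is independent of the scale $\delta$ and of the variable points and subspaces. The value of $C$ may change between occurrences.

An \emph{$s$-Frostman measure} will mean a nonzero, finite, compactly supported Borel measure $\nu$ on $\Hn$ such that $\nu(B_{\mathbb{H}}(p,r))\lesssim r^s$ for all $p\in\Hn$ and $r>0$. Frostman's lemma is used in the following form.

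\begin{lemma}[{\cite{howroyd}, \cite[Chapter 8]{mattila}}]\label{frostman} If $A\subseteq\Hn$ is analytic and $0<s<\dim A$, then there is an $s$-Frostman measure whose support is contained in $A$.
\end{lemma}

The next lemma is the usual comparison of Euclidean and Korányi balls; see \cite{BRS}.

\begin{lemma}\label{comparison} If $\nu$ is an $s$-Frostman measure, then
\[ \nu(B_E(p,r))\lesssim\min\left\{r^{s/2},r^{s-1}\right\}\quad\text{for all $p\in\Hn$ and $0<r\le1$.} \]
\end{lemma}
\begin{proof} It may be assumed that $p$ is within Euclidean distance 1 of $\supp\nu$. Then $p^{-1}\ast B_E(p,r)\subseteq\{(w,t):|w|\le r,\ |t|\le Cr\}$. The latter set lies in a Korányi ball of radius $\lesssim r^{1/2}$, and it is also covered by $\lesssim r^{-1}$ Korányi balls of radius $2r$ centred on the vertical axis.
\end{proof}

The only deep result needed is the decoupling theorem of Bourgain and Demeter for the cone, and it is needed only when $n=1$. It is stated here in its usual rescaled form.

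\begin{theorem}[{\cite[Theorem 1.2]{BD}}]\label{decoupling} Let $\lambda\ge1$, and partition $[0,2\pi)$ into $\lceil\lambda^{1/2}\rceil$ intervals $I$ of equal length. For each $I$, let $f_I\in L^6(\R^3)$ have Fourier transform supported within distance 1 of
\[ \{\xi(\cos\phi,\sin\phi,1):\phi\in I,\ \lambda/2\le|\xi|\le2\lambda\}. \]
Then $\left\|\sum_If_I\right\|_6\le C_\epsilon\lambda^\epsilon\left(\sum_I\|f_I\|_6^2\right)^{1/2}$ for every $\epsilon>0$.
\end{theorem}

\section{Proofs of the lemmas and theorems}
The first lemma reduces the dimension bound to an estimate at a single scale. It plays the part of \cite[Lemma 2.1]{H20}, which comes from \cite{OV}. For a finite Borel measure $\nu$ on $\Hn$, define
\begin{equation}\label{Ndefn} N_\delta(p,V)=\nu\left\{q\in\Hn:\dk(\PV p,\PV q)\le\delta\right\}. \end{equation}
The inequality in \eqref{Ndefn} defines a closed set of triples $(p,q,V)$, so $N_\delta$ is a Borel function.

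\begin{lemma}\label{abstract} Let $\nu$ be a nonzero, finite, compactly supported Borel measure on $\Hn$, let $\Omega\subseteq\G$ be open, and let $s>0$. Suppose that for every $\epsilon>0$,
\begin{equation}\label{moment} \int_\Omega\int N_\delta(p,V)^{1/5}\,d\nu(p)\,d\mu(V)\le C_\epsilon\,\delta^{s/5-\epsilon} \end{equation}
for all sufficiently small $\delta>0$. Then $\dim\PV(\supp\nu)\ge s$ for a.e.~$V\in\Omega$.
\end{lemma}
\begin{proof} Fix $s'\in(0,s)$. By Chebyshev's inequality and \eqref{moment} with $\epsilon=(s-s')/10$,
\[ (\nu\times\mu)\left\{(p,V)\in\Hn\times\Omega:N_{2^{-j}}(p,V)>2^{-js'}\right\}\lesssim2^{-j(s-s')/10} \]
for all large $j$. By the Borel-Cantelli lemma and Fubini's theorem, for a.e.~$V\in\Omega$ there are an integer $j_0$ and a Borel set $F\subseteq\supp\nu$ with $\nu(F)>0$, such that $N_{2^{-j}}(p,V)\le2^{-js'}$ whenever $p\in F$ and $j\ge j_0$. Every closed set $U$ of Korányi diameter at most $2^{-j_0}$ then satisfies
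\[ \nu\left(F\cap\PV^{-1}(U)\right)\le(2\diam U)^{s'}. \]
Summing over a cover of $\PV(\supp\nu)$ gives $\mathcal{H}^{s'}_{\mathbb{H}}(\PV(\supp\nu))>0$. Letting $s'\to s$ along a sequence proves the lemma.
\end{proof}

The next lemma is the positivity statement behind Theorem~\ref{energy}. The composition formula \eqref{semigroup} in its proof is the classical one for twisted convolutions of Gaussians (see \cite[Chapter 5]{folland}). Related Radon and X-ray transforms on the Heisenberg group have been studied by spectral methods in \cite{strichartz,flynn}.

\begin{lemma}\label{gaussian} Fix $\lambda\in\R\setminus\{0\}$. For $a>0$, let $K_a$ be the operator on $L^2(\C^n)$ with kernel
\[ K_a(z,\zeta)=\exp\left(-a|\lambda||z-\zeta|^2+2i\lambda\omega(z,\zeta)\right). \]
Then for all $a\ge1$ and $g\in L^2(\C^n)$,
\[ \left|\langle K_{1/a}g,g\rangle_{L^2}\right|\le a^n\langle K_ag,g\rangle_{L^2}. \]
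\end{lemma}
\begin{proof} Each $K_a$ is bounded by Young's inequality, and is self-adjoint because $\omega$ is antisymmetric. Let $w=z-\zeta$. Since $\omega(z,\zeta+x)+\omega(\zeta+x,\zeta)=\omega(z,\zeta)+\langle iw,x\rangle$, the kernel of $K_aK_b$ is
\[ e^{2i\lambda\omega(z,\zeta)-a|\lambda||w|^2}\int_{\C^n}\exp\left(-(a+b)|\lambda||x|^2+2a|\lambda|\langle w,x\rangle+2i\lambda\langle iw,x\rangle\right)dx. \]
The vectors $w$ and $iw$ are orthogonal and have the same length, so the integral equals
\[ \left(\frac{\pi}{(a+b)|\lambda|}\right)^n\exp\left(\frac{(a^2-1)|\lambda||w|^2}{a+b}\right). \]
Therefore
\begin{equation}\label{semigroup} K_aK_b=\left(\frac{\pi}{(a+b)|\lambda|}\right)^nK_{\frac{ab+1}{a+b}}\quad\text{for all $a,b>0$.} \end{equation}
Given $a\ge1$, choose $b>0$ with $b+b^{-1}=2a$, and put $c=(\pi/(2|\lambda|))^n$. By \eqref{semigroup},
\[ b^nK_b^2=b^{-n}K_{1/b}^2=cK_a,\qquad K_bK_{1/b}=K_{1/b}K_b=ca^{-n}K_{1/a}. \]
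Hence
\[ 2c\left(K_a\pm a^{-n}K_{1/a}\right)=\left(b^{n/2}K_b\pm b^{-n/2}K_{1/b}\right)^2. \]
For either sign the right hand side is the square of a self-adjoint operator, so it is positive semidefinite.
\end{proof}

Measures will be smoothed as follows. Fix a smooth function $\eta\ge0$ with integral 1, supported in $B_{\mathbb{H}}(0,1)$, and let $\eta_\delta(w,t)=\delta^{-2n-2}\eta(w/\delta,t/\delta^2)$. For a finite, compactly supported measure $\nu$, define $\nu_\delta\in C_c^\infty(\Hn)$ by $\nu_\delta(x)=\int\eta_\delta(p^{-1}\ast x)\,d\nu(p)$. As a measure, $\nu_\delta$ is the pushforward of $\nu\times\eta_\delta$ under $(p,g)\mapsto p\ast g$. It satisfies
\begin{equation}\label{mollified} I_{k+2}(\nu_\delta)\le C_n\iint\max\{\dk(p,q),\delta\}^{-k-2}\,d\nu(p)\,d\nu(q). \end{equation}
Indeed, let $g,g'\in B_{\mathbb{H}}(0,\delta)$. If $\dk(p,q)\ge4\delta$, then $\dk(p\ast g,q\ast g')\ge\dk(p,q)/2$. Otherwise $\dk(p\ast g,q\ast g')\le6\delta$, and since $k+2<2n+2$,
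\[ \int\dk(p\ast g,q\ast g')^{-k-2}\eta_\delta(g)\,dg\lesssim\delta^{-2n-2}\int_{B_{\mathbb{H}}(0,6\delta)}\|x\|_{\mathbb{H}}^{-k-2}\,dx\lesssim\delta^{-k-2}. \]

\begin{proof}[Proof of Theorem~\ref{energy}] Suppose first that $\nu$ is a nonnegative function $f\in C_c^\infty(\Hn)$. Define $\Phi\in C_c^\infty(\Hn)$ by $\Phi(g)=\int f(q)f(q\ast g)\,dq$, so that
\begin{equation}\label{autocorrelation} \int\Phi(g)F(g)\,dg=\iint f(p)f(q)F(q^{-1}\ast p)\,dp\,dq \end{equation}
for every locally integrable $F$. The map $(x,v)\mapsto x\ast(v,0)$ from $\Vp\times V$ to $\Hn$ preserves Lebesgue measure, so $\PVs f$ has density $x\mapsto\int_Vf(x\ast(v,0))\,dv$. Since $\mathbb{V}$ is a subgroup, the value of this density at $\PV q$ is $\int_Vf(q\ast(v,0))\,dv$. Thus
\[ \left\|\PVs f\right\|_2^2=\int f(q)\,(\PVs f)(\PV q)\,dq=\int_V\Phi(v,0)\,dv. \]
The group $U(n)$ acts transitively on the unit sphere of $\C^n$, so averaging over $V$ in polar coordinates gives
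\begin{equation}\label{Edefn} \int_\G\left\|\PVs f\right\|_2^2\,d\mu(V)=c_{n,m}E,\qquad E:=\int_{\C^n}\Phi(w,0)|w|^{-k}\,dw. \end{equation}

Let $\gamma=k/2$, and write $\Phi^\lambda(w)=\int\Phi(w,t)e^{-i\lambda t}\,dt$ and $f^\lambda(z)=\int f(z,t)e^{-i\lambda t}\,dt$. For $\lambda\ne0$ and $a>0$ put
\[ Q_\lambda(a)=\int\Phi^\lambda(w)e^{-a|\lambda||w|^2}\,dw=\iint K_a(z,\zeta)f^\lambda(z)\overline{f^\lambda(\zeta)}\,dz\,d\zeta, \]
where the second equality is \eqref{autocorrelation}. Fourier inversion in $t$ and the formula
\[ |w|^{-k}=\frac{|\lambda|^\gamma}{\Gamma(\gamma)}\int_0^\infty a^{\gamma-1}e^{-a|\lambda||w|^2}\,da \]
give
\[ E=\frac1{2\pi\Gamma(\gamma)}\int_\R|\lambda|^\gamma\int_0^\infty a^{\gamma-1}Q_\lambda(a)\,da\,d\lambda. \]
The integral in $(w,a,\lambda)$ converges absolutely, because $\iint|\Phi^\lambda(w)||w|^{-k}\,dw\,d\lambda<\infty$. By Lemma~\ref{gaussian} with $g=\overline{f^\lambda}$, the numbers $Q_\lambda(a)$ are real, and $|Q_\lambda(1/a)|\le a^nQ_\lambda(a)$ for $a\ge1$. The assumption $m\le n$ means that $n-\gamma\le\gamma$, and so
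\begin{align*} \int_0^1a^{\gamma-1}Q_\lambda(a)\,da&=\int_1^\infty a^{-\gamma-1}Q_\lambda(1/a)\,da\\
&\le\int_1^\infty a^{n-\gamma-1}Q_\lambda(a)\,da\le\int_1^\infty a^{\gamma-1}Q_\lambda(a)\,da. \end{align*}
It follows that
\begin{equation}\label{halved} E\le\frac1{\pi\Gamma(\gamma)}\int_{\C^n}\left(\int_1^\infty\int_\R a^{\gamma-1}|\lambda|^\gamma e^{-a|\lambda||w|^2}\Phi^\lambda(w)\,d\lambda\,da\right)dw. \end{equation}
For fixed $w\ne0$, the function $a^{\gamma-1}|\lambda|^\gamma e^{-a|\lambda||w|^2}$ is integrable over $a\ge1$ and $\lambda\in\R$. By Fubini's theorem, the bracket in \eqref{halved} is therefore $\int\Phi(w,t)L(w,t)\,dt$, where
\[ L(w,t)=2\Gamma(\gamma+1)\re\int_1^\infty a^{\gamma-1}\left(a|w|^2+it\right)^{-\gamma-1}\,da. \]
For $t\ne0$ the last integrand has antiderivative $(i\gamma t)^{-1}a^\gamma(a|w|^2+it)^{-\gamma}$. Write $|w|^2+it=Re^{i\phi}$, with $R=\|(w,t)\|_{\mathbb{H}}^2$ and $|\phi|<\pi/2$. Then
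\[ L(w,t)=2\Gamma(\gamma)\re\frac{|w|^{-2\gamma}-(|w|^2+it)^{-\gamma}}{it}=2\Gamma(\gamma)R^{-\gamma-1}\frac{\sin\gamma\phi}{\sin\phi}. \]
Hence $|L(g)|\lesssim\|g\|_{\mathbb{H}}^{-k-2}$. Since $\Phi\ge0$, \eqref{halved} and \eqref{autocorrelation} give $E\lesssim I_{k+2}(f)$. By \eqref{Edefn}, this proves the theorem for $f$.

For general $\nu$, the case just proved, \eqref{mollified} and Fatou's lemma give
\[ \int_\G\liminf_{j\to\infty}\left\|\PVs\nu_{1/j}\right\|_2^2\,d\mu(V)\lesssim I_{k+2}(\nu). \]
For each $V$, the measures $\PVs\nu_{1/j}$ converge weakly to $\PVs\nu$. Whenever the lower limit is finite, $\PVs\nu$ therefore has an $L^2$ density whose squared norm is at most that lower limit. This finishes the proof.
\end{proof}

The following consequence of Theorem~\ref{energy} concerns the Euclidean distance between projections. For $n=1$ it is closely related to the bound for the Euclidean dimension of the projections in \cite{FO}, and to its quantitative form in \cite[Section 2]{H24}.

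\begin{lemma}\label{euclidean} If $\nu$ is an $s$-Frostman measure with $0<s<k+2$, then for $0<\delta\le1$,
\[ \int_\G(\nu\times\nu)\left\{(p,q):|\PV p-\PV q|\le\delta\right\}d\mu(V)\lesssim\delta^{s-1}. \]
\end{lemma}
\begin{proof} If $p\in\supp\nu$ and $g\in B_{\mathbb{H}}(0,\delta)$, then $|p\ast g-p|\lesssim\delta$. On bounded sets the maps $\PV$ are Lipschitz for the Euclidean metric, uniformly in $V$. The integrand is therefore at most
\[ (\nu_\delta\times\nu_\delta)\left\{(p,q):|\PV p-\PV q|\le C\delta\right\}\lesssim\delta^{k+1}\left\|\PVs\nu_\delta\right\|_2^2, \]
by the Cauchy-Schwarz and Young inequalities on $\Vp\cong\R^{k+1}$. Since $s<k+2$, summing over dyadic annuli in \eqref{mollified} gives $I_{k+2}(\nu_\delta)\lesssim\delta^{s-k-2}$. The lemma follows by applying Theorem~\ref{energy} to $\nu_\delta$.
\end{proof}

The next two lemmas describe how the projections of two fixed points move relative to each other. Let $p=(z,t)$ and $q=(\zeta,\tau)$, and write
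\begin{equation}\label{coordinates} y=\frac{z+\zeta}2,\qquad z-\zeta=re,\qquad T=t-\tau-2\omega(z,\zeta), \end{equation}
where $r\ge0$ and $e$ is a unit vector. Then
\begin{equation}\label{difference} (\PV q)^{-1}\ast\PV p=\left(r\pi_{V^\perp}e,\ T-rh_{y,e}(V)\right),\qquad h_{y,e}(V):=4\omega(\pi_Vy,e). \end{equation}
For $n=1$ this identity appears in \cite{H20}. To check it in general, write $z=a+b$ and $\zeta=a'+b'$, with $a,a'\in V$ and $b,b'\in V^\perp$. The last coordinate of the left hand side is $t-\tau-2\omega(a,b)+2\omega(a',b')-2\omega(b,b')$. Since $\omega$ vanishes on $V$, this equals
\[ T-2\omega(a+a',b-b')=T-2\omega(\pi_V(z+\zeta),z-\zeta). \]

For $y\ne0$, define the reflection map $R_y:\G\to S^{2n-1}$ by
\[ R_y(V)=\frac{\pi_Vy-\pi_{V^\perp}y}{|y|}. \]
Since $2\pi_Vy=y+|y|R_y(V)$,
\begin{equation}\label{reflection} h_{y,e}(V)=2\omega(y,e)-2|y|\langle R_y(V),ie\rangle. \end{equation}
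Call a pair $(y,V)$ \emph{regular} if $\pi_Vy\ne0$ and $R_y$ is a submersion at $V$.

\begin{lemma}\label{regular} Let $y_0\in\C^n\setminus\{0\}$. Then $(y_0,V_0)$ is regular for a.e.~$V_0\in\G$. For each such $V_0$ there are an open neighbourhood $\Omega$ of $V_0$, a closed ball $D\subseteq\C^n$ centred at $y_0$ with radius in $(0,|y_0|/2]$, and a constant $c>0$, such that the following hold for all $y\in D$ and all unit vectors $e$.
\begin{enumerate}
\item[(i)] If $V\in\Omega$ and $|\pi_{V^\perp}e|\le c$, then $|\nabla h_{y,e}(V)|\ge c$.
\item[(ii)] If $n\ge2$, then $\mu\{V\in\Omega:|h_{y,e}(V)-a|\le\varrho\}\le c^{-1}\varrho$ for all $a\in\R$ and $\varrho>0$.
\end{enumerate}
\end{lemma}
\begin{proof} It is first shown that $R_{y_0}$ is onto. Given a unit vector $u$, the vectors
\[ x=\tfrac12(y_0+|y_0|u),\qquad x'=\tfrac12(y_0-|y_0|u) \]
are orthogonal. Hence $\omega(x,ix')=0$, and so $x$ and $ix'$ lie in some $n$-dimensional isotropic subspace $W$. Since $W^\perp=iW$, the vector $x'$ lies in $W^\perp$. Any $m$-dimensional subspace $V\subseteq W$ containing $x$ is isotropic and satisfies $\pi_Vy_0=x$, which gives $R_{y_0}(V)=u$.

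By Sard's theorem, $R_{y_0}$ is therefore a submersion at some point. The choice $u=y_0/|y_0|$ shows that $\pi_Vy_0\ne0$ for some $V$. Thus $\det(dR_{y_0}\,dR_{y_0}^*)$ and $|\pi_Vy_0|^2$ are real analytic functions on the connected manifold $\G$, neither of which vanishes identically. Their zero sets have measure zero, which proves the first claim.

Let $(y_0,V_0)$ be regular. If (i) failed for all choices of $\Omega$, $D$ and $c$, then by compactness there would be a unit vector $e\in V_0$ with $\nabla h_{y_0,e}(V_0)=0$. By \eqref{reflection} and the submersion property, $ie$ would be normal to the sphere at $R_{y_0}(V_0)$, so that $R_{y_0}(V_0)=\pm ie$. But $ie\in V_0^\perp$ since $V_0$ is isotropic, whereas $\pi_{V_0}R_{y_0}(V_0)=\pi_{V_0}y_0/|y_0|\ne0$. This contradiction proves (i).

For (ii), choose a smooth map $\Theta$ from a neighbourhood of $V_0$ to $\R^{\dim\G-2n+1}$ such that $(R_{y_0},\Theta)$ has invertible differential at $V_0$. Apply the inverse function theorem to $(y,V)\mapsto(y,R_y(V),\Theta(V))$. After shrinking $D$ and $\Omega$, the maps $(R_y,\Theta)$ with $y\in D$ are injective and bounded on $\Omega$, with Jacobians bounded away from zero uniformly in $y$. By a change of variables, $R_{y\#}(\mu|_\Omega)$ is at most a fixed multiple of surface measure on $S^{2n-1}$. The pushforward of surface measure under $u\mapsto\langle u,ie\rangle$ has density proportional to $(1-x^2)^{(2n-3)/2}$ on $[-1,1]$, and this is bounded when $n\ge2$. Since $|y|\ge|y_0|/2$, (ii) follows from \eqref{reflection} after decreasing $c$.
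\end{proof}

The following lemma contains the gain of a factor $\delta$ described in the introduction. For $p,q\in\Hn$, let
\[ S_\delta(p,q)=\left\{V\in\Omega:\dk(\PV p,\PV q)\le\delta\right\}. \]

\begin{lemma}\label{transversality} Let $D$ and $\Omega$ be as in Lemma~\ref{regular}. There are constants $K,C\ge1$ such that, if $0<\delta\le1$ and if $p=(z,t)$ and $q=(\zeta,\tau)$ are points of $D\times\R$ with $|z-\zeta|\ge K\delta$, then
\[ \mu(S_\delta(p,q))\le C\delta\,\mu\left\{V\in\G:|\PV p-\PV q|\le C\delta\right\}. \]
\end{lemma}
\begin{proof} Use the notation of \eqref{coordinates}, and note that $y\in D$. Write $S=S_\delta(p,q)$ and $h=h_{y,e}$, and let $\rho=\delta/r\le1/K$. By \eqref{difference},
\begin{equation}\label{inS} |\pi_{V^\perp}e|\le\rho\quad\text{and}\quad|h(V)-T/r|\le\delta\rho\qquad\text{for all $V\in S$.} \end{equation}
Let $\{V_j\}$ be a maximal $\rho$-separated subset of $S$, and let $B_j$ and $B_j'$ be the open balls in $\G$ around $V_j$ with radii $\rho$ and $\rho/2$. The balls $B_j$ cover $S$, and the balls $B_j'$ are disjoint.

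If $K\ge1/c$, then $|\nabla h(V_j)|\ge c$ by \eqref{inS} and Lemma~\ref{regular}(i). Take normal coordinates at $V_j$ with first axis in the direction of this gradient. The second derivatives of $h$ are bounded uniformly in $y\in D$ and $e$. So if $K$ is large enough, $B_j$ is a Euclidean ball in these coordinates, and $\partial_1h\ge c/2$ throughout $B_j$. By \eqref{inS}, each line parallel to the first axis then meets $S\cap B_j$ in a set of length $\lesssim\delta\rho$. Hence
\begin{equation}\label{gain} \mu(S\cap B_j)\lesssim\delta\rho^{\dim\G}\lesssim\delta\mu(B_j'). \end{equation}

As a function of $V$, the right hand side of the identity in \eqref{difference} is Euclidean Lipschitz with constant $\lesssim r$. Its Euclidean norm is at most $2\delta$ at $V_j$, and is therefore $\lesssim\delta+r\rho=2\delta$ on $B_j'$. Left multiplication by $\PV q$ is an affine map with Euclidean Lipschitz constant at most $1+2|\zeta|\lesssim1$, so
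\[ |\PV p-\PV q|\lesssim\delta\quad\text{for all $V\in\bigcup_jB_j'$.} \]
Summing \eqref{gain} over $j$ proves the lemma.
\end{proof}

When $n=1$, part (ii) of Lemma~\ref{regular} is not available, and the next lemma takes its place. It is a quantitative form of the restricted projection theorem of Käenmäki, Orponen and Venieri \cite{KOV}. Estimates of this type are known (see \cite{PYZ,GGM,Hlength} and \cite[Section 3]{H24}), and the method of proof goes back to Wolff \cite{wolff}. A proof is given in order to have the exact form needed here. For $\phi\in[0,2\pi)$ and $x\in\R^3$, let
\[ \ell_\phi(x)=x_1\cos\phi+x_2\sin\phi+x_3. \]

\begin{lemma}\label{restricted} Let $0<\varrho\le R$ and $M>0$. Let $\sigma$ be a Borel measure supported in a Euclidean ball of radius $R$ in $\R^3$, such that $\sigma(B_E(x,r))\le Mr$ for all $x\in\R^3$ and $r\ge\varrho$. Then for every $\epsilon>0$,
\[ \int_0^{2\pi}\!\int\left(\sigma\{x':|\ell_\phi(x-x')|\le\varrho\}\right)^{1/5}d\sigma(x)\,d\phi\le C_\epsilon(R/\varrho)^\epsilon(M\varrho)^{1/5}\sigma(\R^3), \]
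where $C_\epsilon$ depends only on $\epsilon$.
\end{lemma}
\begin{proof} By translating and rescaling, it may be assumed that $\sigma$ is supported in $B_E(0,1)$ and that $R=1$. Write $\|\sigma\|=\sigma(\R^3)\le M$ and $\sigma_\phi=\ell_{\phi\#}\sigma$. Let $J\ge0$ be the integer with $2^J\le\varrho^{-1}<2^{J+1}$. Fix an even Schwartz function $\psi\ge0$ on $\R$, with $\psi\ge1$ on $[-2,2]$ and $\supp\widehat\psi\subseteq[-1,1]$. Put $\psi_J(u)=2^J\psi(2^Ju)$ and $F(\phi,u)=(\sigma_\phi\ast\psi_J)(u)$; all convolutions in this proof are Euclidean.

Partition $\R$ into intervals $U$ of length $\varrho$, and let $3U$ be the concentric closed intervals of length $3\varrho$. Then $F(\phi,u)\gtrsim\varrho^{-1}\sigma_\phi(3U)$ for $u\in U$. The left hand side in the lemma is therefore at most
\[ \int_0^{2\pi}\sum_U\sigma_\phi(3U)^{6/5}\,d\phi\lesssim\varrho^{1/5}\|F\|_{L^{6/5}([0,2\pi]\times\R)}^{6/5}. \]
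By a Littlewood-Paley decomposition, $\psi_J=\sum_{j=0}^J\kappa_j$, where the $\kappa_j$ are even Schwartz functions with $\|\kappa_j\|_1\lesssim1$ and $\|\kappa_0\|_{6/5}\lesssim1$, and where $\widehat{\kappa_j}$ is supported in $\{2^{j-1}\le|\xi|\le2^{j+1}\}$ for $j\ge1$. Let $F_j(\phi,u)=(\sigma_\phi\ast\kappa_j)(u)$. Since $J\lesssim\varrho^{-\epsilon}$ and $\epsilon$ is arbitrary, it suffices to prove that
\begin{equation}\label{dyadicpiece} \|F_j\|_{6/5}\lesssim2^{j\epsilon}M^{1/6}\|\sigma\|^{5/6},\qquad0\le j\le J. \end{equation}
For $j=0$ this follows from $\|F_0\|_{6/5}\lesssim\|\sigma\|$ and $\|\sigma\|\le M$.

Let $j\ge1$ and $\lambda=2^j$. Fix a Schwartz function $\chi$ on $\R^3$ with $|\chi|\ge1$ on $B_E(0,1)$ and $\supp\widehat\chi\subseteq B_E(0,1)$. For $g\in C_c^\infty([0,2\pi]\times\R)$ and each interval $I$ from Theorem~\ref{decoupling}, define
\begin{align*} A_Ig(x)&=\chi(x)\int_I(g(\phi,\cdot)\ast\kappa_j)(\ell_\phi(x))\,d\phi\\
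&=\frac{\chi(x)}{2\pi}\int_I\int_\R\widehat g(\phi,\xi)\widehat{\kappa_j}(\xi)e^{i\xi\ell_\phi(x)}\,d\xi\,d\phi, \end{align*}
where $\widehat g$ is the Fourier transform in the second variable. The first formula gives $\|A_Ig\|_\infty\lesssim\lambda^{-1/2}\|g\|_{L^\infty(I\times\R)}$. In the second formula, fix $x_3$ and treat $\xi>0$ and $\xi<0$ separately. The change of variables $(\phi,\xi)\mapsto\xi(\cos\phi,\sin\phi)$ has Jacobian $|\xi|\ge\lambda/2$. Plancherel's theorem in $(x_1,x_2)$, followed by integration in $x_3$ using the decay of $\chi$, gives $\|A_Ig\|_2\lesssim\lambda^{-1/2}\|g\|_{L^2(I\times\R)}$. By interpolation,
\[ \|A_Ig\|_6\lesssim\lambda^{-1/2}\|g\|_{L^6(I\times\R)}. \]
The functions $A_Ig$ have the Fourier supports required in Theorem~\ref{decoupling}. Hence their sum $G=\sum_IA_Ig$ satisfies
\begin{equation}\label{smoothing} \|G\|_6\lesssim\lambda^{\epsilon+1/6}\Big(\sum_I\|A_Ig\|_6^6\Big)^{1/6}\lesssim\lambda^{\epsilon-1/3}\|g\|_6, \end{equation}
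by decoupling and Hölder's inequality.

Since $\widehat G$ is supported in $B_E(0,4\lambda)$, there is a fixed Schwartz function $\Lambda$ such that $G=G\ast\Lambda_\lambda$, where $\Lambda_\lambda(x)=\lambda^3\Lambda(\lambda x)$. Thus $|G|^6\lesssim|G|^6\ast|\Lambda_\lambda|$. As $\lambda^{-1}\ge\varrho$, the hypothesis on $\sigma$ gives $\int|\Lambda_\lambda(x-x')|\,d\sigma(x)\lesssim M\lambda^2$ for every $x'$. Therefore $\int|G|^6\,d\sigma\lesssim M\lambda^2\|G\|_6^6$, and by \eqref{smoothing},
\[ \left|\iint F_j\,g\,du\,d\phi\right|\le\int|G|\,d\sigma\lesssim\|\sigma\|^{5/6}M^{1/6}\lambda^{1/3}\|G\|_6\lesssim\lambda^\epsilon M^{1/6}\|\sigma\|^{5/6}\|g\|_6. \]
This proves \eqref{dyadicpiece} by duality, and hence the lemma.
\end{proof}

The preceding lemmas can now be combined to verify the hypothesis of Lemma~\ref{abstract}.

\begin{lemma}\label{mainlemma} Let $D$ and $\Omega$ be as in Lemma~\ref{regular}, let $0<s<k+2$, and let $\nu$ be an $s$-Frostman measure supported in $D\times\R$. Then \eqref{moment} holds for every $\epsilon>0$ and all sufficiently small $\delta>0$.
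\end{lemma}
\begin{proof} Let $K$ be the constant from Lemma~\ref{transversality}. Throughout, $p=(z,t)$ and $q=(\zeta,\tau)$ are points of $\supp\nu$, and the notation of \eqref{coordinates} is used. Write $N_\delta=N^{\mathrm{far}}+N^{\mathrm{near}}$, where the two terms are obtained by restricting \eqref{Ndefn} to those $q$ with $r\ge K\delta$ and with $r<K\delta$. It suffices to prove \eqref{moment} for each term.

By Fubini's theorem, Lemma~\ref{transversality} and Lemma~\ref{euclidean},
\begin{align*} \int_\Omega\int N^{\mathrm{far}}\,d\nu\,d\mu&=\iint_{r\ge K\delta}\mu(S_\delta(p,q))\,d\nu(p)\,d\nu(q)\\
&\lesssim\delta\int_\G(\nu\times\nu)\left\{(p,q):|\PV p-\PV q|\le C\delta\right\}d\mu(V)\\
&\lesssim\delta^s. \end{align*}
Hölder's inequality gives \eqref{moment} for $N^{\mathrm{far}}$.

Two facts will be used for $N^{\mathrm{near}}$. First, if $r<K\delta$ and $S_\delta(p,q)$ is nonempty, then $|T|\lesssim\delta^2+r$ by \eqref{difference}. Since $t-\tau=T+2r\omega(e,\zeta)$, this implies
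\begin{equation}\label{close} |p-q|\lesssim\delta^2+r\lesssim\delta. \end{equation}
Second, for any fixed $C$,
\begin{equation}\label{linear} \nu(B_E(x,\varrho))\lesssim\delta^{s-2}\varrho\quad\text{for all $x\in\Hn$ and $\delta^2\le\varrho\le C\delta$.} \end{equation}
This follows from Lemma~\ref{comparison}, using the bound $\varrho^{s/2}$ and $\varrho\ge\delta^2$ if $s\le2$, and using the bound $\varrho^{s-1}$ and $\varrho\le C\delta$ if $s>2$.

Suppose that $n\ge2$, and that $r<K\delta$. By \eqref{difference}, Lemma~\ref{regular}(ii) and \eqref{close},
\[ \mu(S_\delta(p,q))\lesssim\frac{\delta^2}{\delta^2+r}\lesssim\frac{\delta^2}{\max\{\delta^2,|p-q|\}}, \]
and $S_\delta(p,q)$ is empty unless $q\in B_E(p,C\delta)$. Summing over dyadic annuli and using \eqref{linear} gives, for each $p$,
\[ \int_\Omega N^{\mathrm{near}}(p,V)\,d\mu(V)\lesssim\int_{B_E(p,C\delta)}\frac{\delta^2\,d\nu(q)}{\max\{\delta^2,|p-q|\}}\lesssim\delta^s|\log\delta|. \]
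Integrating in $p$ and applying Hölder's inequality gives \eqref{moment} for $N^{\mathrm{near}}$.

It remains to treat $N^{\mathrm{near}}$ when $n=1$. In this case the last coordinate of $P_{\mathbb{V}_\theta^\perp}(z,t)$ is
\[ t-2\langle z,e^{i\theta}\rangle\langle z,ie^{i\theta}\rangle=t-\im\left(e^{-2i\theta}z^2\right)=\ell_{2\theta}(\Psi(z,t)), \]
where $\Psi(z,t)=(iz^2,t)\in\C\times\R=\R^3$. Since $\omega$ vanishes on the line $V_\theta^\perp$,
\begin{equation}\label{lastcoordinate} V_\theta\in S_\delta(p,q)\quad\Longrightarrow\quad|\ell_{2\theta}(\Psi(p)-\Psi(q))|\le\delta^2. \end{equation}
The map $\Psi$ is Euclidean bi-Lipschitz on $D\times\R$, because $|y_0|\le|z+\zeta|\le3|y_0|$ for all $z,\zeta\in D$.

Partition $\R^3$ into Euclidean cubes $Q$ of side $\delta$, and let $Q^*$ be the concentric Euclidean balls of radius $C\delta$. By \eqref{close}, $C$ can be chosen so that every $q$ contributing to $N^{\mathrm{near}}(p,V_\theta)$ with $p\in Q$ lies in $Q^*$. Let $\sigma_Q=\Psi_\#(\nu|_{Q^*})$. This measure is supported in a ball of radius $\lesssim\delta$. The preimage under $\Psi$ of a ball of radius $\varrho$ meets $Q^*\cap\supp\nu$ in a set of Euclidean diameter $\lesssim\min\{\varrho,\delta\}$, so by \eqref{linear},
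\[ \sigma_Q(B_E(x,\varrho))\lesssim\delta^{s-2}\varrho\quad\text{for all $x\in\R^3$ and $\varrho\ge\delta^2$.} \]
By \eqref{lastcoordinate}, and Lemma~\ref{restricted} with $\varrho=\delta^2$, $R=C\delta$ and $M=C\delta^{s-2}$,
\begin{align*} &\int_\Omega\int_QN^{\mathrm{near}}(p,V)^{1/5}\,d\nu(p)\,d\mu(V)\\
&\qquad\lesssim\int_0^{2\pi}\!\int\left(\sigma_Q\{x':|\ell_\phi(x-x')|\le\delta^2\}\right)^{1/5}d\sigma_Q(x)\,d\phi\\
&\qquad\lesssim\delta^{s/5-\epsilon}\nu(Q^*). \end{align*}
The balls $Q^*$ have bounded overlap, so summing over $Q$ gives \eqref{moment} for $N^{\mathrm{near}}$. This finishes the proof of the lemma.
\end{proof}

The main theorem now follows from Theorem~\ref{energy} and Lemmas~\ref{abstract} and~\ref{mainlemma}.

\begin{proof}[Proof of Theorem~\ref{maintheorem}] It may be assumed that $\dim A>0$. Let $0<s<\min\{\dim A,k+2\}$, and use Lemma~\ref{frostman} to choose an $s$-Frostman measure $\nu$ with $\supp\nu\subseteq A$. If $\supp\nu$ is contained in the vertical axis, then it is fixed by every $\PV$, and so $\dim\PV A\ge\dim\supp\nu\ge s$ for all $V$.

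Otherwise, fix $(y_0,t_0)\in\supp\nu$ with $y_0\ne0$. Let $V_0$ be such that $(y_0,V_0)$ is regular, and let $D$ and $\Omega$ be given by Lemma~\ref{regular}. The restriction of $\nu$ to $D\times\R$ is nonzero, so it is an $s$-Frostman measure. Applying Lemma~\ref{mainlemma} and Lemma~\ref{abstract} to this restriction gives
\[ \dim\PV A\ge s\quad\text{for a.e.~$V\in\Omega$.} \]
Countably many of the open sets $\Omega$ cover the set of all such $V_0$, and this set has full measure by Lemma~\ref{regular}. Hence $\dim\PV A\ge s$ for a.e.~$V\in\G$. Letting $s$ increase to $\min\{\dim A,k+2\}$ along a sequence proves the first assertion.

If $\dim A>k+2$, then $A$ contains the support of an $s$-Frostman measure $\nu$ with $s>k+2$, and such a measure has $I_{k+2}(\nu)<\infty$. By Theorem~\ref{energy}, the compact set $\PV(\supp\nu)\subseteq\PV A$ has positive Lebesgue measure in $\Vp$ for a.e.~$V$. A Korányi ball of radius $r$ centred in $\Vp$ meets $\Vp$ in a set of Lebesgue measure $\lesssim r^{k+2}$. Therefore $\mathcal{H}^{k+2}_{\mathbb{H}}(\PV A)>0$ for a.e.~$V\in\G$.
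\end{proof}

\end{document}
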